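\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ha}{\mathscr{H}}
\newcommand{\Le}{\mathscr{L}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\cc}{d_{cc}}
\newcommand{\pf}{\noindent{\em Proof: }}
\newcommand{\epf}{\hfill$\square$\medskip}
\newcommand{\rem}{\noindent{\em Remark: }}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Lem}[Pro]{Lemma}
\newtheorem{Thm}[Pro]{Theorem}
\newtheorem{Def}[Pro]{Definition}
\newtheorem{MThm}{Theorem}
\renewcommand{\theMThm}{\Alph{MThm}}
\numberwithin{equation}{section}

\begin{document}

\title{Unit density does not imply rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the conjecture that a subset of a metric space whose Hausdorff measure has density one is rectifiable. First, for every integer $n\ge 2$ we construct a closed subset of $\ell^1$ in which each ball of radius $r$ has $n$-dimensional Hausdorff measure exactly $(2r)^n$. This set is purely unrectifiable, whether rectifiability is modeled on $\R^n$, on a Carnot group, or on any other homogeneous group. Second, we show that unit density does not even force the dimension to be an integer: spaces with the same properties exist in every real dimension $s\ge 9$. Third, we realize these spaces inside Carnot groups, for left invariant distances biLipschitz equivalent to the Carnot-Carath\'eodory distance.
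\end{abstract}

\maketitle

\section{Introduction}

The oldest characterization of rectifiable sets is by their density. Let $\Ha^s$ be the Hausdorff measure of a metric space, computed from the sums $\sum(\diam E_i)^s$ with no normalizing constant. A Borel set $E$ with $0<\Ha^s(E)<\infty$ has {\em unit density} if
\[
\lim_{r\to0}\frac{\Ha^s(E\cap B(x,r))}{(2r)^s}=1\qquad\text{for $\Ha^s$-almost every $x\in E$.}
\]
In Euclidean space, this happens if and only if $s$ is an integer and $E$ is $s$-rectifiable. The theorem is due to Besicovitch (\cite{Bes}), Marstrand (\cite{Mar1}, \cite{Mar2}) and Mattila (\cite{Mat1}). Preiss (\cite{Pre}) later showed that a positive and finite limit suffices.

In a general metric space the mere existence of the limit says little, as the line with the distance $|x-y|^{1/2}$ shows. The value one has been expected to be different. Kirchheim (\cite{Kir}) proved that rectifiable subsets of any metric space have unit density, and Preiss and Ti\v{s}er (\cite{PT}) proved the converse for $s=1$. It is a long-standing conjecture that the converse always holds:
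\begin{quote}
{\em A subset of a metric space with unit density is rectifiable.}
\end{quote}
See \cite{JM} for this formulation and \cite{Mat2} for a survey of the subject.

Carnot groups have been a principal testing ground for the conjecture. Pauls (\cite{Pauls}) called a set $N$-rectifiable if it is a Lipschitz image of a subset of a Carnot group $N$. He showed that such subsets of Carnot groups have tangent cones and, for the suitably normalized spherical measure, density one, and he asked how far properties of this kind characterize them. For the Hausdorff measure, Rigot (\cite{Rigot}) related the density of a Carnot group to the isodiametric problem, and used this to disprove the generalized Besicovitch $\frac12$-conjecture. The densities in her examples are less than one. Julia and Merlo (\cite{JM}) proved the unit density conjecture in homogeneous groups with certain norms. In general metric spaces, Bate (\cite{Bate1}) characterized rectifiability by tangent spaces, so that the remaining problem was to show that unit density forces flat tangents.

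We show that it does not. The conjecture fails in every integer dimension left open by \cite{PT}, and it is not repaired by allowing the larger class of models proposed in \cite{Pauls}.

\begin{MThm}\label{A}
For every integer $n\ge2$ there is a closed subset $X$ of $\ell^1$, of topological dimension one, such that
\begin{itemize}
\item $\Ha^n(X\cap B(x,r))=(2r)^n$ for all $x\in X$ and all $r>0$;
\item $X$ is purely $N$-unrectifiable for every homogeneous group $N$ of Hausdorff dimension $n$. In particular, $X$ is purely $n$-unrectifiable.
\end{itemize}
\end{MThm}

See section 2 for the precise definitions. Any closed ball of $X$ is a compact counterexample to the conjecture. For $n=2$ the space is explicit:
\[
X=\Big\{(y,a)\ \Big|\ y\in\R,\ a\subset\Z\text{ bounded above}\Big\},\qquad
d\big((y,a),(y',a')\big)=|y-y'|+\sum_{j\in a\sd a'}2^j ,
\]
where $\sd$ is the symmetric difference. The spaces of theorem \ref{A} are foliated by lines, and one might hope that this trace of rectifiability is forced. It is not: theorem \ref{nolines} gives spaces of density one at every point that are purely $1$-unrectifiable as well.

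Next, we turn to the other half of the Euclidean theorem, the integrality of the dimension.

\begin{MThm}\label{B}
For every real number $s\ge9$ there is a proper metric space $X$ with a transitive group of isometries such that $\Ha^s(B(x,r))=(2r)^s$ for all $x\in X$ and $r>0$. It is purely $N$-unrectifiable for every homogeneous group $N$ of Hausdorff dimension $s$.
\end{MThm}

We have not tried to optimize the number $9$, and we do not know which non-integer dimensions below it occur. Finally, all of these spaces can be found in Carnot groups. By a blow-up of $E$ at $x$ we mean a local Hausdorff limit of the dilated sets $h_{1/r_i}(x^{-1}E)$ with $r_i\to0$.

\begin{MThm}\label{C}
Let $s$ be an integer with $s\ge2$, or a real number with $s\ge 9$. There are a Carnot group $M$, a left invariant distance $d$ on $M$ biLipschitz equivalent to the Carnot-Carath\'eodory distance, and a closed set $E\subset M$ such that
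\begin{itemize}
\item $\Ha^s(E\cap B(x,r))=(2r)^s$ for all $x\in E$ and $r>0$;
\item $E$ is purely $N$-unrectifiable for every homogeneous group $N$ of Hausdorff dimension $s$;
\item no blow-up of $E$ is a homogeneous subgroup of $M$.
\end{itemize}
For $s=2$ one may take $M=\mathbb{H}^1\times\R$, with the dilation $h_2$ a homothety of $d$.
\end{MThm}

The distances in theorem \ref{C} are not homogeneous under all dilations, so there is no conflict with \cite{JM}. Our examples do not decide the conjecture for such distances, nor for finite dimensional normed spaces.

The proofs rest on one observation about weighted Hamming cubes. Such a cube can have balls of measure exactly $cr^\delta$; the Cantor factor in the example above appears for this reason in Bate's classification of $1$-uniform spaces (\cite{Bate2}). Unit density requires more, namely that balls have the largest measure among sets of their diameter, and this fails for the cube. We show that it becomes true after taking the $\ell^1$ sum with a line. The combinatorial lemma behind this is a relative of Kleitman's diametric theorem (\cite{Kle}) and of the theorem of Erd\H{o}s, Herzog and Sch\"onheim (\cite{EHS}) that a down-closed family of sets has a permutation sending each member to a disjoint one. In a non-integer dimension, the measure of a ball is a power of the radius times a periodic function of its logarithm. To prove theorem \ref{B}, we add four more Euclidean directions, with a norm chosen to average this function over exactly one period.

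Section 2 fixes notation and gives criteria for unit density and for pure unrectifiability. Section 3 proves the isodiametric inequality. Theorems \ref{A} and \ref{B} are proved in sections 4 and 5, section 6 removes the lines, and section 7 proves theorem \ref{C}.

\section{Background results}

\subsection{Distances and measures}
Balls are closed, and $\Le^m$ is Lebesgue measure on $\R^m$. The letter $C$ denotes a constant that may change from line to line. By a {\em metric group} we mean an abelian locally compact group $X$ with a translation invariant distance that induces the topology and has compact balls. We fix a Haar measure $\mu$ and write
\[
|x|=d(0,x),\qquad V(r)=\mu(B(0,r)).
\]

\begin{Def}
A metric group is {\bf isodiametric} if $\mu(A)\le V(r)$ for every compact set $A$ with $\diam A\le 2r$.
\end{Def}

Passing to the closure, the same inequality then holds for every Borel set. The next lemma is the standard link between this property and the density.

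\begin{Lem}\label{density}
Let $X$ be a metric group and let $c,s>0$. Suppose that, as $r\to0$,
\begin{enumerate}
\item $V(r)=(c+o(1))(2r)^s$;
\item $\mu(A)\le(c+o(1))(2r)^s$, uniformly over compact sets with $\diam A\le2r$.
\end{enumerate}
Then $\mu=c\,\Ha^s$, and $\Ha^s$ has density one at every point. In particular, if $X$ is isodiametric and $V(r)=c(2r)^s$ for all $r$, then $\Ha^s(B(x,r))=(2r)^s$ for all $x$ and $r$.
\end{Lem}

\pf Applying (2) to the closures of the members of a fine cover gives $\mu\le c\,\Ha^s$. By (1) and the $5r$-covering lemma, $\Ha^s\le C\mu$, so $\mu$-null sets are $\Ha^s$-null. Also by (1), $\mu$ is doubling on small balls, so the Vitali covering theorem applies (\cite{Fed}, 2.8.17). Thus an open set $U$ of finite measure is, up to a null set, a disjoint union of balls of radii $r_i\le\epsilon$. As $\epsilon\to0$,
\[
\sum_i(2r_i)^s\le(c^{-1}+o(1))\,\mu(U).
\]
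Hence $c\,\Ha^s(U)\le\mu(U)$, and outer regularity extends this to Borel sets. \epf

The upper bound used only covers by balls. So the Hausdorff measure in all our examples agrees with the spherical measure used in \cite{Pauls}.

\subsection{Rectifiability modeled on homogeneous groups}
A {\em homogeneous group} is a simply connected nilpotent Lie group $N$ with a left invariant distance inducing its topology and a one-parameter group of automorphisms $h_t$, $t>0$, where $h_t$ multiplies distances by $t$. If $s$ is the Hausdorff dimension of $N$, then $\Ha^s$ is a Haar measure and balls have measure proportional to $r^s$. Examples are $\R^n$, the Carnot groups, and their closed dilation invariant subgroups with the restricted distance. The last we call {\em homogeneous subgroups}.

\begin{Def}
Let $N$ be a homogeneous group of Hausdorff dimension $s$. A metric space $X$ is {\bf purely $N$-unrectifiable} if $\Ha^s(f(U))=0$ for every $U\subset N$ and every Lipschitz map $f:U\to X$. For $N=\R^n$ we say {\bf purely $n$-unrectifiable}.
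\end{Def}

\begin{Lem}\label{chain}
Let $U$ be a closed subset of a homogeneous group, and let $g$ be a Lipschitz map from $U$ to an ultrametric space. If $x$ is a density point of $U$, then $\diam g(U\cap B(x,r))=o(r)$.
\end{Lem}

\pf Fix $\epsilon>0$. Since the group is connected, $B(e,1)\subset B(e,\epsilon)^k$ for some $k$. By translation and dilation, each $x'\in B(x,r)$ is joined to $x$ by a chain of at most $k$ steps of length at most $\epsilon r$. For small $r$, every point of $B(x,k\epsilon r)$ is within $\epsilon r$ of $U$, because $x$ is a density point. So if $x'\in U$, there is a chain in $U$ from $x$ to $x'$ with steps at most $3\epsilon r$. The ultrametric inequality gives $d(g(x),g(x'))\le3\epsilon r\,\mathrm{Lip}(g)$. \epf

\begin{Lem}\label{unrect}
Let $X$ be a metric group and $p:X\to K$ a Lipschitz homomorphism to a group with an invariant ultrametric $\|\cdot\|$. Suppose that
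\begin{equation}\label{thin}
\lim_{\epsilon\to0}\ \limsup_{r\to0}\ r^{-s}\,\Ha^s\big\{x\in X\ \big|\ |x|\le r,\ \|p(x)\|\le\epsilon r\big\}=0.
\end{equation}
Then $X$ is purely $N$-unrectifiable for every homogeneous group $N$ of Hausdorff dimension $s$.
\end{Lem}

\pf Let $f:U\to X$ be Lipschitz. As $X$ is complete, we may assume that $U$ is compact. Fix $\eta>0$. By lemma \ref{chain} applied to $p\circ f$, and by (\ref{thin}), each density point $x$ of $U$ satisfies
\[
\Ha^s\big(f(U\cap B(x,r))\big)\le\eta r^s
\]
for all small $r$. Cover almost all of $U$ by disjoint balls of this kind with radii $r_i\le1$. Then $\sum r_i^s\le C$, where $C$ depends only on $U$. Since $f$ takes null sets to null sets, $\Ha^s(f(U))\le C\eta$. \epf

\section{An isodiametric inequality}

Let $w=(w_j)_{j\in\Z}$ be an increasing sequence of positive numbers with $\sum_{j<0}w_j<\infty$ and $w_j\to\infty$ as $j\to\infty$.

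\begin{Def}
Let $K_w$ be the group, under symmetric difference, of the subsets of $\Z$ that are bounded above, with
\[
|a|=\sum_{j\in a}w_j,\qquad d(a,a')=|a\sd a'|.
\]
Let $X_w=\R\times K_w$, with $|(y,a)|=|y|+|a|$.
\end{Def}

Both are metric groups. The map $(y,a)\mapsto\big(y,(w_j\mathbf{1}_a(j))_j\big)$ is an isometry of $X_w$ onto a closed subset of $\ell^1$. The subgroups $K^n=\{a\subset(-\infty,n)\}$ are compact and open, and we normalize the Haar measure $\nu$ of $K_w$ by $\nu(K^n)=2^n$. On $X_w$ we use $\mu=\Le^1\times\nu$. With $v(t)=\nu\{|a|\le t\}$, we have
\begin{equation}\label{vol}
V(r)=2\int_{K_w}(r-|a|)_+\,d\nu(a)=2\int_0^rv(t)\,dt.
\end{equation}

We begin with a statement about finite cubes. It says that the members of any family can be paired off so that they are, on average, as far apart as disjoint members of some family of the same size would be.

\begin{Lem}\label{match}
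Let $I$ be a finite set with nonnegative weights $w_i$, and put $|q|=\sum_{i\in q}w_i$ for $q\subset I$. For every family $E$ of subsets of $I$, there are a permutation $\pi$ of $E$ and a family $E^*$ of subsets of $I$ with $\#E^*=\#E$ such that
\[
\sum_{q\in E}|q\sd\pi(q)|\ \ge\ 2\sum_{q\in E^*}|q|.
\]
\end{Lem}

\pf We use induction on $\#I$, the case $I=\emptyset$ being trivial. Pick $i\in I$. We say that $q\in E$ {\em lies over} $q\setminus\{i\}$. Let $F$ be the family of subsets of $I\setminus\{i\}$ with at least one member of $E$ over them, and let $G\subset F$ consist of those with two. Then $\#E=\#F+\#G$. The inductive hypothesis gives pairs $(\pi_F,F^*)$ and $(\pi_G,G^*)$. Put
\[
E^*=F^*\cup\{q\cup\{i\}\mid q\in G^*\},
\]
so that $\#E^*=\#E$.

To construct $\pi$, form a bipartite multigraph on a left and a right copy of $F$. It has an $F$-edge from $q$ on the left to $\pi_F(q)$ on the right for each $q\in F$, and a $G$-edge from $q$ to $\pi_G(q)$ for each $q\in G$. The degree of a vertex equals the number of members of $E$ over it, and there are $2\,\#G$ vertices of degree two. At each vertex, choose a bijection between the incident edges and the members of $E$ over that vertex. Each edge then joins two members of $E$, and together the edges define a permutation $\pi$ of $E$. Call an edge {\em good} if exactly one of its two members contains $i$.

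We claim that the bijections can be chosen to give at least $2\,\#G$ good edges. Each component of the graph is a path or a cycle.
\begin{itemize}
\item On a path, move from one end to the other. At each interior vertex, choose the bijection that makes the arriving edge good.
\item On a cycle, each vertex meets one $F$-edge and one $G$-edge. At left vertices give the member containing $i$ to the $F$-edge, and at right vertices give it to the $G$-edge. Then every edge is good.
\end{itemize}
In both cases, the component has at least as many good edges as vertices of degree two. This proves the claim, and so
\begin{align*}
\sum_{q\in E}|q\sd\pi(q)|
&\ge\sum_{q\in F}|q\sd\pi_F(q)|+\sum_{q\in G}|q\sd\pi_G(q)|+2w_i\,\#G\\
&\ge2\sum_{q\in F^*}|q|+2\sum_{q\in G^*}(|q|+w_i)=2\sum_{q\in E^*}|q|.
\end{align*}
\epf

\begin{Pro}\label{isod}
The metric group $X_w$ is isodiametric.
\end{Pro}

\pf Let $A\subset X_w$ be compact with $\diam A\le2r$. Choose $n$ with $A\subset\R\times K^n$. For $l<n$, let $I=\{l,\dots,n-1\}$, and for $q\subset I$ put
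\[
A_q=\{y\in\R\mid(y,a)\in A\text{ for some $a$ with }a\cap I=q\}.
\]
These sets are compact. Let $E=\{q\mid A_q\ne\emptyset\}$, and for $q\in E$ let $g(q)=\frac12\diam A_q$. If $q,q'\in E$, then
\[
(\max A_q-\min A_{q'})+(\max A_{q'}-\min A_q)=2g(q)+2g(q').
\]
So some $y\in A_q$ and $y'\in A_{q'}$ have $|y-y'|\ge g(q)+g(q')$. The bound on the diameter of $A$ now gives
\[
g(q)+g(q')+|q\sd q'|\le2r .
\]
Take $\pi$ and $E^*$ from lemma \ref{match}, put $q'=\pi(q)$, and sum over $E$:
\[
2\sum_{q\in E}g(q)\ \le\ 2r\,\#E-2\sum_{q\in E^*}|q|\ =\ 2\sum_{q\in E^*}(r-|q|)\ \le\ 2\sum_{q\subset I}(r-|q|)_+ .
\]
Each set $\{a\in K^n\mid a\cap I=q\}$ has measure $2^l$. Therefore
\[
\mu(A)\le2^l\sum_{q\in E}2g(q)\le2\int_{K^n}\big(r-|a\cap I|\big)_+\,d\nu(a).
\]
As $l\to-\infty$, $|a\cap I|\to|a|$ uniformly on $K^n$. By (\ref{vol}), $\mu(A)\le V(r)$. \epf

\rem The line is essential. For $w_j=2^j$, the subgroup $K^n$ has diameter $2^n$ and twice the measure of a ball of radius $2^{n-1}$ in $K_w$. It is also instructive to compare with the Euclidean argument of \cite{Mar1} and \cite{Mat1}. There, unit density provides, for two points $x$ and $z$ of the set, a third point $z'$ with $|z'-x|\approx|z-x|$ and $|z-z'|\approx2|z-x|$. Strict convexity then makes $z'$ close to the reflection of $z$ in $x$. In $\ell^1$, any two vectors of equal norm with disjoint supports are antipodal in this sense, and no reflection need be present.

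\section{Unit density in integer dimensions}

For $\delta>0$, put $\theta=2^{1/\delta}$. Write $K_\delta$ and $X_\delta$ for the groups of section 3 with weights $w_j=\theta^j$. Shifting each subset of $\Z$ by one is an automorphism of $K_\delta$ that multiplies distances by $\theta$ and $\nu$ by $2$. Hence $v(\theta t)=2v(t)$, and by (\ref{vol}),
\begin{equation}\label{scale}
v(t)\le Ct^\delta,\qquad V(\theta r)=\theta^{\delta+1}V(r).
\end{equation}
The formula $\|a\|=w_{\max a}$, with $\|\emptyset\|=0$, defines an invariant ultrametric on $K_\delta$. Since the weights grow geometrically,
\begin{equation}\label{ultra}
\|a\|\le|a|\le C\|a\|.
\end{equation}

\begin{Lem}\label{power}
If $\delta$ is an integer, then $v(t)=c_0t^\delta$ for some $c_0>0$ and all $t \ge 0$.
\end{Lem}

\pf For $\delta=1$, the map $a\mapsto|a|$ is binary expansion, and it takes $\nu$ to Lebesgue measure on $[0,\infty)$. In general, put $a_i=\{j\mid\delta j+i\in a\}$ for $0\le i<\delta$. The map $a\mapsto(a_0,\dots,a_{\delta-1})$ is a measure preserving isomorphism from $K_\delta$ to the product of $\delta$ copies of $K_1$. Since $\theta^\delta=2$, it carries $|a|$ to $\sum_i\theta^i|a_i|$. So $v(t)$ is the volume of the simplex $\{u\in[0,\infty)^\delta\mid\sum_i\theta^iu_i\le t\}$. \epf

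\noindent{\em Proof of theorem \ref{A}:} Let $X=X_\delta$ with $\delta=n-1$. It is a closed subset of $\ell^1$. It has topological dimension one, because $K_\delta$ has dimension zero. By lemma \ref{power} and (\ref{vol}), $V(r)$ is a constant multiple of $r^n$. Proposition \ref{isod} and lemma \ref{density} show that $\Ha^n$ is a multiple of $\mu$ and that $\Ha^n(B(x,r))=(2r)^n$ in $X$.

By (\ref{scale}) and (\ref{ultra}),
\[
\mu\{(y,a)\mid|y|\le r,\ \|a\|\le\epsilon r\}\le2r\,v(C\epsilon r)\le C\epsilon^\delta r^n.
\]
So lemma \ref{unrect} applies to the projection onto $K_\delta$. \epf

Since $V$ is continuous, spheres are null sets. Thus a closed ball of $X$ is a compact, purely unrectifiable set with unit density, as claimed in the introduction.

\section{Unit density in fractional dimensions}

For general $\delta$, the group $X_\delta$ is still isodiametric, but (\ref{scale}) says only that $V(r)/r^{\delta+1}$ is periodic in $\log r$. We first show that a Euclidean factor can be added, with a great deal of freedom in the norm, without losing the isodiametric property. Let $|z|_\infty$ be the maximum norm on $\R^m$.

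\begin{Lem}\label{product}
Let $X$ be an isodiametric metric group, and let $\Phi$ be a norm on $\R^2$ with $\Phi(u,t)=\Phi(|u|,|t|)$. Then $X\times\R^m$, with $|(x,z)|=\Phi(|x|,|z|_\infty)$, is an isodiametric metric group.
\end{Lem}

\pf The norm $\Phi$ is nondecreasing in each variable on the positive quadrant, so the formula defines a distance. Let $A$ be compact with $\diam A\le2r$, and let $A_x\subset\R^m$ be its slice over $x\in X$. For $t>0$, put
\[
E_t(A)=\{x\in X\mid\Le^m(A_x)\ge(2t)^m\}.
\]
By Fubini's theorem, it suffices to show that $\mu(E_t(A))\le\mu(E_t(B))$ for every $t$, where $B$ is the ball of radius $r$ about $0$.

Suppose $x,x'\in E_t(A)$. By the Brunn-Minkowski inequality, the compact set $A_x-A_{x'}$ has volume at least $(4t)^m$. So it contains a vector $z$ with $|z|_\infty\ge2t$, and therefore
\[
\Phi\big(\tfrac12d(x,x'),\,t\big)\le r.
\]
In particular, if $E_t(A)$ is nonempty, then $u=\max\{u'\ge0\mid\Phi(u',t)\le r\}$ is defined, and $\diam E_t(A)\le2u$. As $X$ is isodiametric, $\mu(E_t(A))\le V(u)$. On the other hand,
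\[
E_t(B)=\{x\mid\Phi(|x|,t)\le r\}=B_X(0,u).
\]
\epf

Now fix $\delta\ge4$, and put $\theta=2^{1/\delta}$ and $\alpha=\delta+1$. Define
\[
\kappa(u)=\int_{\max(u,1)}^\theta t^{-\alpha-1}\,dt,\qquad 0\le u\le\theta,
\]
and let $\kappa(u)=0$ for $u>\theta$.

\begin{Lem}\label{concave}
The function $\rho=\kappa^{1/4}$ is concave and nonincreasing on $[0,\theta]$.
\end{Lem}

\pf It is continuous, constant on $[0,1]$, and decreasing on $[1,\theta]$. So it suffices to check that $\kappa\kappa''\le\frac34(\kappa')^2$ on $(1,\theta)$. There $\kappa(u)=(u^{-\alpha}-\theta^{-\alpha})/\alpha$. Since $\theta^\alpha=2\theta$,
\[
\frac{\kappa\kappa''}{(\kappa')^2}
=\frac{\alpha+1}{\alpha}\Big(1-\frac{u^\alpha}{\theta^\alpha}\Big)
\le\frac{\alpha+1}{\alpha}\Big(1-\frac1{2\theta}\Big).
\]
We have $\alpha\ge5$ and $\theta\le2^{1/4}<\frac43$, so the right side is less than $\frac65\cdot\frac58=\frac34$. \epf

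\noindent{\em Proof of theorem \ref{B}:} Let $\delta=s-5\ge4$. By lemma \ref{concave}, the set
\[
\{(u,t)\mid|u|\le\theta,\ |t|\le\rho(|u|)\}
\]
is the unit ball of a norm $\Phi$ as in lemma \ref{product}. Give $X=X_\delta\times\R^4$ the corresponding distance. It is isodiametric by proposition \ref{isod} and lemma \ref{product}.

Let $\mu$ and $V$ refer to $X_\delta$. The slice of the ball $B_X(0,r)$ over $x\in X_\delta$ is a cube of volume $(2r)^4\kappa(|x|/r)$. By Fubini's theorem, the measure of this ball is
\begin{align*}
(2r)^4\int_{X_\delta}\kappa\Big(\frac{|x|}r\Big)\,d\mu(x)
&=(2r)^4\int_1^\theta V(rt)\,t^{-\alpha-1}\,dt\\
&=16\,r^{4+\alpha}\int_r^{\theta r}\frac{V(t)}{t^\alpha}\,\frac{dt}t .
\end{align*}
By (\ref{scale}), the function $V(t)/t^\alpha$ is invariant under $t\mapsto\theta t$, so the last integral does not depend on $r$. As $4+\alpha=s$, lemma \ref{density} gives $\Ha^s(B(x,r))=(2r)^s$.

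Finally, the part of $B_X(0,r)$ on which $\|a\|\le\epsilon r$ has measure at most $Cr^5v(C\epsilon r)\le C\epsilon^\delta r^s$. So lemma \ref{unrect} applies again. \epf

\section{Removing the lines}

The density is a limit, so it is insensitive to slowly varying changes in the two factors of $X_\delta$, provided that they cancel in the volume. We use this freedom to destroy all rectifiable curves.

\begin{Thm}\label{nolines}
For every integer $n\ge2$ there is a metric group in which $\Ha^n$ has density one at every point, and which is purely $1$-unrectifiable. It is also purely $N$-unrectifiable for every homogeneous group $N$ of Hausdorff dimension $n$.
\end{Thm}

\pf Let $\delta=n-1$, $\theta=2^{1/\delta}$ and $L(t)=\log_\theta(1/t)$. Take the weights $w_j=\theta^j/|j|$ for $j<0$ and $w_j=\theta^j$ for $j\ge0$. Since $w_{j+1}\ge\theta w_j$, (\ref{ultra}) still holds. Choose an increasing concave homeomorphism $\phi$ of $[0,\infty)$ equal to $tL(t)^\delta$ near $0$. Its inverse $\psi$ is convex, and $\psi(t)\sim t/L(t)^\delta$ as $t\to0$. Let
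\[
X=\R\times K_w,\qquad|(y,a)|=\phi(|y|)+|a|,\qquad\mu=\Le^1\times\nu.
\]

First, we claim that $v(t)\sim c_0(tL(t))^\delta$ as $t\to0$, with $c_0$ as in lemma \ref{power}. Write $|a|_\theta=\sum_{j\in a}\theta^j$ and $L=L(t)$, and fix $\eta\in(0,1)$. Suppose that $t$ is small and that $|a|\le t$ or $|a|_\theta\le tL$. Then every $j\in a$ satisfies $j\le-(1-\eta)L$. The indices $j<-(1+\eta)L$ contribute at most $Ct^{1+\eta}$ to $|a|_\theta$. Hence
\[
(1-\eta)L\,|a|\le|a|_\theta\le(1+\eta)L\,|a|+Ct^{1+\eta},
\]
and so
\[
\{|a|_\theta\le(1-\eta)tL\}\subset\{|a|\le t\}\subset\{|a|_\theta\le(1+\eta)tL+Ct^{1+\eta}\}.
\]
The claim follows from lemma \ref{power}. As a result, with $c_1=2c_0/n$,
\[
W(r):=2\int(r-|a|)_+\,d\nu=2\int_0^rv(t)\,dt\sim c_1r^nL(r)^\delta .
\]

Next, we verify the hypotheses of lemma \ref{density}. Let $A\subset X$ be compact with $\diam A\le2r$. Its first coordinates differ by at most $\psi(2r)$, and $\phi(t)\ge2rt/\psi(2r)$ for $t\le\psi(2r)$ by concavity. So multiplying the first coordinate by $2r/\psi(2r)$ takes $A$ to a set of diameter at most $2r$ in $X_w$. By proposition \ref{isod},
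\[
\mu(A)\le\frac{\psi(2r)}{2r}\,W(r)\sim c_1r^n.
\]
In the other direction, convexity gives $\psi(u)\ge(u-\eta r)_+\,\psi(\eta r)/(\eta r)$ for $u\ge0$. Thus
\[
V(r)=2\int\psi\big((r-|a|)_+\big)\,d\nu\ge\frac{\psi(\eta r)}{\eta r}\,W((1-\eta)r)\sim c_1(1-\eta)^nr^n.
\]
So $V(r)\sim c_1r^n$, and $\Ha^n$ is a multiple of $\mu$ with density one everywhere. The set in (\ref{thin}) has $\mu$-measure at most $2\psi(r)v(C\epsilon r)$, which is at most $C\epsilon^\delta r^n$ for small $r$. Hence lemma \ref{unrect} applies.

Last, let $U\subset\R$ be compact and let $f=(f_1,f_2):U\to X$ be $\Lambda$-Lipschitz. Then
\[
|f_1(x)-f_1(x')|\le\psi(\Lambda|x-x'|)=o(|x-x'|).
\]
Extend $f_1$ affinely across the gaps of $U$. The extension is Lipschitz in the Euclidean sense, and its derivative vanishes almost everywhere on $U$. Let $x$ be a density point of $U$ and let $x'\in U\cap B(x,r)$. Summing over the gaps $J$ between $x$ and $x'$, and using the convexity of $\psi$,
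\[
|f_1(x)-f_1(x')|\le\sum_J\psi(\Lambda|J|)\le\frac{\psi(\Lambda r)}r\sum_J|J|=o(1)\,\psi(\Lambda r).
\]
For fixed $\eta>0$ we have $\phi(\eta\psi(\Lambda r))\sim\eta\Lambda r$. Therefore $\phi(|f_1(x)-f_1(x')|)=o(r)$. Lemma \ref{chain} gives the same estimate for $f_2$, so $\diam f(U\cap B(x,r))=o(r)$. The Vitali covering theorem now yields $\Ha^1(f(U))=0$. \epf

\section{Subsets of Carnot groups}

We place $K_\delta$ in the center of a Carnot group. Fix $\delta\ge1$, so that $\theta=2^{1/\delta}\le2$, and fix an integer $\lambda\ge2\delta$. Put
\[
b_j=2^{\lfloor j\lambda/\delta\rfloor},\qquad q_j=b_{j+1}/b_j .
\]
Then $\frac12\theta^{\lambda j}<b_j\le\theta^{\lambda j}$, and $q_j$ is an integer with $4\le q_j\le2\theta^\lambda$. For $t\in\R$, define
\[
\sigma(t)=\inf\Big\{\sum_j|c_j|\theta^j\ \Big|\ t=\sum_jc_jb_j,\ c_j\in\Z\Big\},
\]
the infimum being over sequences with $\sum|c_j|\theta^j<\infty$. The function $\sigma$ is even and subadditive. For such a sequence, $\sum|c_j|b_j\le(\sum|c_j|\theta^j)^\lambda$. Also, every positive number has an expansion with digits $0\le c_j<q_j$. These two facts give a constant $C_0\ge1$ with
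\begin{equation}\label{snow}
|t|^{1/\lambda}\le\sigma(t)\le C_0|t|^{1/\lambda}.
\end{equation}

\begin{Lem}\label{digits}
The map $F(a)=\sum_{j\in a}b_j$ satisfies $\sigma(F(a)-F(a'))=|a\sd a'|$ for all $a,a'\in K_\delta$.
\end{Lem}

\pf Write $t=F(a)-F(a')=\sum e_jb_j$, where $e_j=\pm1$ for $j\in a\sd a'$ and $e_j=0$ otherwise. This shows that $\sigma(t)\le|a\sd a'|$. Let $t=\sum c_jb_j$ be another admissible expansion, and define the carries
\[
\gamma_j=\frac1{b_j}\sum_{i\ge j}(e_i-c_i)b_i=\frac1{b_j}\sum_{i<j}(c_i-e_i)b_i.
\]
By the first formula they are integers, they vanish for large $j$, and
\[
c_j=e_j+q_j\gamma_{j+1}-\gamma_j .
\]
Considering separately the cases $\gamma_{j+1}=0$ and $|\gamma_{j+1}|\ge1$, we get
\[
|c_j|\ge|e_j|+(q_j-2)|\gamma_{j+1}|-|\gamma_j|\ge|e_j|+\theta|\gamma_{j+1}|-|\gamma_j|.
\]
Multiply by $\theta^j$ and sum over $j\ge J$. The carries telescope, leaving
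\[
\sum_{j\ge J}|c_j|\theta^j\ge\sum_{j\ge J}|e_j|\theta^j-|\gamma_J|\theta^J .
\]
Since $b_i/b_J\le\theta^{i-J}$ for $i<J$, the second formula for the carries gives $|\gamma_J|\theta^J\le\sum_{i<J}|c_i-e_i|\theta^i$. This tends to $0$ as $J\to-\infty$. \epf

\noindent{\em Proof of theorem \ref{C}:} Let $\delta=s-1$ if $s$ is an integer, and $\delta=s-5$ otherwise. Let $G$ be any Carnot group of step $\lambda$. Choose $Z$ in its top layer with $\cc(e,\exp Z)=1$, so that $\cc(e,\exp tZ)=|t|^{1/\lambda}$. Define
\[
|g|_G=\inf_{t\in\R}\big\{\sigma(t)+C_0\,\cc(\exp tZ,g)\big\}.
\]
As $Z$ is central, this function is symmetric and subadditive. By (\ref{snow}),
\[
\cc(e,g)\le|g|_G\le C_0\,\cc(e,g).
\]
Moreover $|\exp tZ|_G=\sigma(t)$, because $\sigma(t')+C_0|t-t'|^{1/\lambda}\ge\sigma(t')+\sigma(t-t')\ge\sigma(t)$. By lemma \ref{digits}, the map $a\mapsto\exp(F(a)Z)$ is an isometric embedding of $K_\delta$ into $G$.

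If $s$ is an integer, let $M=G\times\R$ with the norm $|g|_G+|y|$. Otherwise, let $M=G\times\R\times\R^4$ with the norm $\Phi(|g|_G+|y|,|z|_\infty)$, where $\Phi$ is as in section 5. In each case we obtain a left invariant distance biLipschitz equivalent to the Carnot-Carath\'eodory distance of $M$. The set
\[
E=\exp(F(K_\delta)Z)\times\R^p,\qquad p=1\text{ or }5,
\]
is isometric to the space of theorem \ref{A} or \ref{B}, respectively. It is complete, hence closed, and the first two assertions follow.

A blow-up of $E$ has the form $\exp(SZ)\times\R^p$, where $S$ is a limit of rescalings of $F(K_\delta)-F(a)$ for some $a$. For every $j$, the set $F(K_\delta)-F(a)$ contains $b_j$ or $-b_j$. Also, since $\sum_{i<j}b_i\le b_j/3$, no point of $F(K_\delta)$ lies in $(b_j/3,b_j)+b_{j+1}\Z$. So $F(K_\delta)-F(a)$ omits an interval of length $2b_j/3$ within distance $2b_j$ of the origin. The ratios $q_j$ are bounded, so both properties pass to the limit, and $S$ is neither $\{0\}$ nor $\R$. Thus the blow-up is not a homogeneous subgroup.

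For $s=2$, take $\lambda=2$ and $G=\mathbb{H}^1$. Then $b_j=4^j$ and $\sigma(4t)=2\sigma(t)$, so $h_2$ multiplies the distance by $2$. \epf

\begin{thebibliography}{99}

\bibitem{Bate1} D. Bate, {\em Characterising rectifiable metric spaces using tangent spaces}, Invent. Math. {\bf 230} (2022), 995--1070.

\bibitem{Bate2} D. Bate, {\em On 1-regular and 1-uniform metric measure spaces}, preprint, 2023.

\bibitem{Bes} A. S. Besicovitch, {\em On the fundamental geometrical properties of linearly measurable plane sets of points (II)}, Math. Ann. {\bf 115} (1938), 296--329.

\bibitem{EHS} P. Erd\H{o}s, M. Herzog and J. Sch\"onheim, {\em An extremal problem on the set of noncoprime divisors of a number}, Israel J. Math. {\bf 8} (1970), 408--412.

\bibitem{Fed} H. Federer, {\em Geometric measure theory}, Springer, 1969.

\bibitem{JM} A. Julia and A. Merlo, {\em On sets with unit Hausdorff density in homogeneous groups}, Forum Math. Sigma {\bf 11} (2023).

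\bibitem{Kir} B. Kirchheim, {\em Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. {\bf 121} (1994), 113--123.

\bibitem{Kle} D. J. Kleitman, {\em On a combinatorial conjecture of Erd\H{o}s}, J. Combinatorial Theory {\bf 1} (1966), 209--214.

\bibitem{Mar1} J. M. Marstrand, {\em Hausdorff two-dimensional measure in $3$-space}, Proc. London Math. Soc. (3) {\bf 11} (1961), 91--108.

\bibitem{Mar2} J. M. Marstrand, {\em The $(\varphi,s)$ regular subsets of $n$-space}, Trans. Amer. Math. Soc. {\bf 113} (1964), 369--392.

\bibitem{Mat1} P. Mattila, {\em Hausdorff $m$ regular and rectifiable sets in $n$-space}, Trans. Amer. Math. Soc. {\bf 205} (1975), 263--274.

\bibitem{Mat2} P. Mattila, {\em Rectifiability; a survey}, arXiv:2112.00540.

\bibitem{Pauls} S. D. Pauls, {\em A notion of rectifiability modeled on Carnot groups}, Indiana Univ. Math. J. {\bf 53} (2004), 49--81.

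\bibitem{Pre} D. Preiss, {\em Geometry of measures in $\R^n$: distribution, rectifiability, and densities}, Ann. of Math. (2) {\bf 125} (1987), 537--643.

\bibitem{PT} D. Preiss and J. Ti\v{s}er, {\em On Besicovitch's $\frac12$-problem}, J. London Math. Soc. (2) {\bf 45} (1992), 279--287.

\bibitem{Rigot} S. Rigot, {\em Isodiametric inequality in Carnot groups}, Ann. Acad. Sci. Fenn. Math. {\bf 36} (2011), 245--260.

\end{thebibliography}

\end{document}
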